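\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\S{\mathbb{S}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\ep{\varepsilon}
\def\Re{\mathop{\rm Re}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}

\newtheorem{defi}{Definition}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
\rule{14cm}{1.5pt}\vspace{0.5cm}

{\Large \bf The Dirichlet problem for the $H$-system\\[0.3cm]
and solutions of unbounded energy}\\
\vspace{0.3cm}\rule{14cm}{1.5pt}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Brezis and Coron proved that the equation $\Delta u=2H\,u_x\wedge u_y$,
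$H\neq0$, has two solutions on the disc for each non-constant boundary
datum $g$ with $|H|\max|g|<1$. We show that for an open and dense set of
these data in $W^{1,2}(\S^1,\R^3)$ it has infinitely many, with energies
tending to infinity. In particular, the number of solutions is not
generically finite even among smooth data, and there is no a priori energy
bound even for trigonometric polynomials. The proof inserts any large
number of apparent poles into a holomorphic potential, with estimates that
do not depend on that number.
\end{abstract}

\section{Introduction}

The $H$-system $\Delta u=2H\,u_x\wedge u_y$, for a map $u$ from the unit
disc $\D$ into $\R^3$, is a basic model among conformally invariant
variational problems. Its conformal solutions parametrize the surfaces of
constant mean curvature $H$. If $H\neq0$ we may take $H=1$ after a
dilation, and the Dirichlet problem reads
\begin{equation}\label{dir}
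\left\{\begin{array}{ll}
\Delta u=2\,u_x\wedge u_y & \text{in }\D,\\
u=g & \text{on }\S^1=\partial\D .
\end{array}\right.
\end{equation}
We take $g$ in $\cB=W^{1,2}(\S^1,\R^3)$. Solutions are understood to be
smooth in $\D$, continuous in $\overline\D$, and of finite energy
$\int_\D|\nabla u|^2$.

Hildebrandt \cite{Hil} solved \eqref{dir} when $\max|g|\le1$, and Wente
\cite{Wen} showed that the solution is unique if $g$ is constant. For
non-constant $g$ with $\max|g|<1$, Brezis and Coron \cite{BrCo1} found a
second solution, as part of their proof of Rellich's conjecture; see also
\cite{Str1,Ste}. They later described the blow-up of solutions with
\emph{bounded} energy \cite{BrCo2}. Further solutions have been found
for small data by means of concentrated spheres. Isobe \cite{Iso} obtained
multiplicity results in this regime, and Chanillo and Malchiodi \cite{ChMa}
produced solutions with any given number of spheres, for data that depend
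on that number. Recent work on related problems with rotationally symmetric
boundary conditions can be found in \cite{GHHLW,MaNu}.

These results leave open the \emph{multiplicity problem} for \eqref{dir}:

\begin{quote}
Is the number of solutions finite for a generic boundary datum? Is the
energy of the solutions bounded in terms of the datum?
\end{quote}

Our aim is to answer both questions in the negative. We prove that
\emph{for every $g$ in an open and dense subset of
$\{g\in\cB:\max|g|<1\}$, problem \eqref{dir} has a sequence of solutions
whose energies tend to infinity}. More generally, any datum with a solution
in $C^1(\overline\D)$ lies in the closure of an open set of data with this
property. As far as we know, no datum admitting solutions of unbounded
energy has appeared in the literature.

Several of our tools are classical. We use the spectral parameter of
harmonic map theory \cite{Uhl} and the representation by holomorphic
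potentials of Dorfmeister, Pedit and Wu \cite{DPW}. Poles of a potential
that produce no singularity were studied by Dorfmeister and Haak
\cite{DoHa}. The use of Darboux transformations and Hermite polynomials to
obtain equations without monodromy is known from \cite{DuGr,Obl}, and the
change of variable that reduces an equation to Weber's is that of Langer
\cite{Lan}. The new point is that arbitrarily many such poles can be added
to \emph{every} potential in a fixed open set, leaving its holomorphic part
unchanged, and with bounds independent of the number of poles.

The paper has the following structure. Section 2 proves this last fact for
linear systems $Y'=\mu MY$, by complex analysis alone. In Section 3 we
recall the holomorphic representation of the $H$-system, transfer the
result of Section 2 to general potentials, and show that the map from
potentials to boundary data is a submersion at a non-degenerate solution.
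Section 4 contains the main result, Theorem \ref{main}. There we place the
poles in a small disc near $\S^1$, correct the boundary values exactly, and
bound the energy from below by the number of poles. The consequences for
the multiplicity problem are drawn in Section 5.

\section{Linear systems without monodromy}

In this Section $w$ is a complex variable and $'=d/dw$. We start with a
transformation of Darboux type.

\begin{lem}\label{darboux}
Let $\kappa\in\C\setminus\{0\}$, and let $A,\psi$ be holomorphic on a
simply connected domain. Assume that $A'$ has no zeros, that the zeros of
$\psi$ are simple, and that $(\psi'/A')'/\psi$ is holomorphic. Put
$W=\psi'/(\kappa\psi)$, let $R$ be a meromorphic function such that
$r=R+(W/A')'$ is holomorphic, and define
\begin{equation}\label{eme}
M=\begin{pmatrix} W-AR & 2AW-A^2R-A'/\kappa\\ R & AR-W\end{pmatrix}.
\end{equation}
\begin{enumerate}
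\item[a)] If $\mu\neq0,\kappa$, every solution of $Y'=\mu MY$ is single
valued, and $C_\mu Y$ is holomorphic at the zeros of $\psi$, where
$$C_\mu=\begin{pmatrix} W/A' & 1/\mu-1/\kappa\\ 0& A'/W\end{pmatrix}
\begin{pmatrix}1&A\\0&1\end{pmatrix}.$$
\item[b)] $Y=\psi^{-1}(-A,1)^T$ solves $Y'=\kappa MY$.
\end{enumerate}
\end{lem}

\begin{proof}
The function
$$\phi=W^2-\frac{A'R}{\kappa}
=\frac{A'(\psi'/A')'}{\kappa^2\psi}-\frac{A'r}{\kappa}$$
is holomorphic. Given a local solution $Y=(Y_1,Y_2)^T$, set
$$p=Y_1+AY_2,\qquad
q=\frac{W}{A'}\,p+\Big(\frac1\mu-\frac1\kappa\Big)Y_2 .$$
Then $Y_2'=\mu(Rp-WY_2)$ and $p'=\mu Wp+A'(1-\mu/\kappa)Y_2$, so that
\begin{equation}\label{pq}
p'=\mu A'q,\qquad q'=\big(r+\mu\phi/A'\big)p .
\end{equation}
This system has holomorphic coefficients. Hence $p,q$ are holomorphic on
the whole domain, and $Y_2$ is meromorphic with at most simple poles. As
$W$ has a simple pole at each zero of $\psi$, the vector
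$C_\mu Y=(q,A'Y_2/W)^T$ is holomorphic there. Part b) follows by
substitution.
\end{proof}

We want to prescribe the holomorphic part of \eqref{eme}. Here and later
we use the following form of the surjectivity theorem of Graves \cite{Gra}.

\begin{lem}\label{graves}
Let $L$ be a bounded operator between Banach spaces, with a linear right
inverse $L^\dagger$ of norm at most $N$. Let $\cE$ be a map on the closed
ball of centre $x_0$ and radius $r$, such that $\cE-L$ is Lipschitz with
constant $1/(2N)$. Then $\cE(x)=y$ has a solution in this ball whenever
$\|y-\cE(x_0)\|\le r/(2N)$. If $L,L^\dagger$ are complex linear and $\cE$
is holomorphic, the solution can be chosen holomorphic in $y$ and in any
holomorphic parameters of $\cE$.
\end{lem}

\begin{proof}
The map $f\mapsto f+y-\cE(x_0+L^\dagger f)$ is a $\frac12$-contraction of
the ball $\|f\|\le r/N$. Its fixed point is the uniform limit of the
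iterates of $0$.
\end{proof}

Consider the square $K=\{|\Re w|+|\Im w|\le1\}$. Let $\cA$ be the Banach
algebra of functions in $C^1(K)$ that are holomorphic in the interior,
with norm $\|f\|=\sup|f|+\sup|f'|$. For real $\kappa\ge1$, let
$\cA_\kappa=\{f\in\cA:f'\in\cA\}$, with norm
$\|f\|_\kappa=\|f\|+\|f'\|/\kappa$. The shape of $K$ is what makes the
next estimate uniform.

\begin{lem}\label{lineal}
For every $\kappa\ge1$ and $f\in\cA$ there are $\alpha\in\cA_\kappa$ and
$c\in\C$, depending linearly on $f$, such that
\begin{equation}\label{edo}
w\alpha-\frac{\alpha'}{2\kappa}=f-c,\qquad
\|\alpha\|_\kappa+|c|\le C\|f\|,
\end{equation}
where $C$ does not depend on $\kappa$.
\end{lem}

\begin{proof}
Define $c$ by
$$e^{-\kappa}\big(f(1)+f(-1)-2c\big)
+2\kappa\int_{-1}^1e^{-\kappa\tau^2}(f(\tau)-c)\,d\tau=0 .$$
It is the mean of $f$ for a probability measure, so $|c|\le\sup|f|$. The
function
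$$\alpha(w)=e^{\kappa(w^2-1)}(f(1)-c)
+2\kappa\int_w^1e^{\kappa(w^2-\tau^2)}(f(\tau)-c)\,d\tau$$
solves the equation. By the choice of $c$ it satisfies
$\alpha(\pm1)=\pm(f(\pm1)-c)$, that is, $\alpha'(\pm1)=0$.

The sides of $K$ are $w=\pm(1-s)\pm is$, $0\le s\le1$, and on them
$\Re w^2=1-2s$. If $w\beta-\beta'/(2\kappa)=h$, integration along a side
from its real vertex gives
$$|\beta(w)|\le|\beta(\pm1)|
+2\sqrt2\,\kappa\sup|h|\int_0^se^{-2\kappa(s-\tau)}d\tau
\le|\beta(\pm1)|+\sqrt2\sup|h| .$$
The maximum principle then bounds $\beta$ on $K$. We apply this first to
$\beta=\alpha$, $h=f-c$, and next to $\beta=\alpha'$, $h=f'-\alpha$.
Finally, $\alpha''/\kappa=2(w\alpha'+\alpha-f')$.
\end{proof}

If $f$ is meromorphic with finitely many poles, all in $|w|<1/5$, we write
$f=f_++f_-$, where $f_-$ is the sum of its principal parts. By Cauchy's
formula, a bound for $f$ on a circle $|w|=r_1\ge1/5$ bounds $wf_-$ and the
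derivatives of $f_-$ on $|w|\ge r_2$, for any $r_2>r_1$. The maximum
principle then bounds $f_+$ in terms of the values of $f$ outside that
circle. \emph{These bounds do not involve the number of poles.}

\begin{teo}\label{poles}
There are positive constants $t_0,\delta_0,C$ and an integer $n_0$ with
the following property. Let
$$m^0(w)=\begin{pmatrix}w&2w^2+t_0\\0&-w\end{pmatrix}.$$
For every $n\ge n_0$ and every traceless matrix $m$ with entries in $\cA$
and $\|m-m^0\|<\delta_0$, there are data $\kappa,A,\psi,R$ as in Lemma
\ref{darboux} on the interior of $K$ such that:
\begin{enumerate}
\item $|\kappa|\ge1$, $\|A\|\le C$, and $\psi$ has exactly $n$ zeros, all
in $|w|<1/5$.
\item The matrix \eqref{eme} satisfies $M_+=m$.
\item On $|w|\ge1/4$ we have $|M_-|\le C$, and $M_-$ depends
holomorphically on $m$.
\end{enumerate}
\end{teo}

\begin{proof}
Write $m_1,m_2,m_3$ for the entries $m_{11},m_{12},m_{21}$. Let
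$0<t_0\le1/600$, to be fixed below, and put $\kappa_0=n/t_0$. Our unknowns
are $A,\zeta\in\cA_{\kappa_0}$ and $c,t\in\C$, subject to
\begin{equation}\label{ball}
\|A-w\|_{\kappa_0}<\tfrac1{20},\quad\|\zeta-w\|_{\kappa_0}<\tfrac1{20},
\quad|c|<1,\quad|t-t_0|<\tfrac{t_0}2 .
\end{equation}
We put $\kappa=n/t$.

Let $x_1,\dots,x_n$ be the zeros of the Hermite polynomial $H_n$. They are
simple and satisfy $|x_j|\le\sqrt{2n+1}$, see \cite{Sze}. Thus the numbers
$\zeta_j=ix_j/\sqrt\kappa$ satisfy $|\zeta_j|\le\sqrt{3|t|}\le1/10$. By
Hermite's equation $H_n''-2xH_n'+2nH_n=0$, the function
$$Z(\zeta)=e^{\kappa\zeta^2/2}\prod_{j=1}^n(\zeta-\zeta_j)
\quad\text{satisfies}\quad
Z_{\zeta\zeta}=\big(\kappa^2\zeta^2+(2n+1)\kappa\big)Z .$$
Define $\psi=(A'/\zeta')^{1/2}Z(\zeta)$. Taking $A$ as a coordinate, and
denoting by $\{\zeta,A\}$ the Schwarzian derivative, we have
$$\psi_{AA}=\Big(\zeta_A^2\big(\kappa^2\zeta^2+(2n+1)\kappa\big)
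-\tfrac12\{\zeta,A\}\Big)\psi .$$
Hence $(\psi'/A')'/\psi$ is holomorphic. By Rouch\'e's theorem, $\psi$ has
exactly $n$ zeros, which are simple and lie in $|w|\le3/20$. Moreover,
$$W=\zeta\zeta'+\frac1{2\kappa}\Big(\log\frac{A'}{\zeta'}\Big)'+tS,
\qquad S=\frac1n\sum_{j=1}^n\frac{\zeta'}{\zeta-\zeta_j},$$
and $|S|\le21$ for $|w|\ge1/5$. Now set
$$R=m_3-t\big((S/A')_-\big)',\qquad \widehat W=m_1+(AR)_++tS_- .$$
Then $R+(W/A')'$ is holomorphic and $R_+=m_3$. Consider the map
$\cE=(\cE_1,\cE_2)$ with values in $\cA\times\cA$ given by
\begin{align*}
\cE_1&=\frac{\zeta^2}2+\frac1{2\kappa}\log\frac{A'}{\zeta'}-c
-\int_0^w\big(m_1+(AR)_+-tS_+\big),\\
\cE_2&=\big(2A\widehat W-A^2R\big)_+-\frac{A'}\kappa-m_2 .
\end{align*}
We have $\cE_1'=W-\widehat W$. So $\cE_1=0$ implies $W=\widehat W$ and
$(W-AR)_+=m_1$. Therefore $\cE=0$ implies $M_+=m$.

The map $\cE$ is holomorphic on the set given by \eqref{ball} and
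$\|m-m^0\|<1$, and is bounded there independently of $n$. Indeed,
$\kappa^{-1}A'$ and $\kappa^{-1}\log(A'/\zeta')$ are bounded in $\cA$ by
the definition of $\|\cdot\|_{\kappa_0}$. The function $S_+$ is uniformly
bounded and only appears under the integral. The other terms are
controlled by the bounds on $f_\pm$ noted above.

Take $m=m^0$ and $A=\zeta=w$. Then $S=S_-=1/w+O(1/w^2)$ at infinity and
$R=-tS'$. So $(wR)_+=0$, $(wS)_+=1$, $(w^2R)_+=t$, and
\begin{equation}\label{error}
\cE(w,w,c,t)=\big(-c,\ (1-1/n)t-t_0\big).
\end{equation}
Let $x_0=(w,w,0,t_0)$, and define
$$L(\alpha,\beta,\dot c,\dot t)=
\Big(w\beta-\frac{\beta'}{2\kappa_0}+\frac{\alpha'}{2\kappa_0}-\dot c,\ \
2w\alpha-\frac{\alpha'}{\kappa_0}+(1-1/n)\dot t\Big).$$
We apply Lemma \ref{lineal} to the second component and then to the
first. This shows that for $n\ge2$ the operator $L$ has a right inverse
bounded by an absolute constant $N$.

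For $m=m^0$, the derivatives of $\cE$ at $x_0$ with respect to $c,t$ agree
with those of $L$, by \eqref{error}. The derivatives with respect to
$A,\zeta$ differ from those of $L$ only through the terms that contain
$S$. At $t=t_0$ each of these terms is $t_0$ times a holomorphic function
of $(A,\zeta)$, which is bounded on \eqref{ball} by an absolute constant.
Hence $\|d\cE_{x_0}-L\|\le Ct_0$ with $C$ absolute. We fix $t_0$ so that
$Ct_0\le1/(4N)$.

By Cauchy's estimates there is now $r>0$, independent of $n$, such that
$\cE-L$ is Lipschitz with constant $1/(2N)$ on the ball of radius $r$
about $x_0$, whenever $\|m-m^0\|<r$. By \eqref{error},
$$\|\cE(x_0)\|\le t_0/n+C\|m-m^0\| .$$
So, for suitable $n_0$ and $\delta_0$, Lemma \ref{graves} gives a solution
of $\cE=0$ that is holomorphic in $m$. The matrix $M$ is bounded on the
circle $|w|=2/9$ independently of $n$, and this yields the bound for $M_-$.
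\end{proof}

\section{Holomorphic potentials for the $H$-system}

We identify $\R^3$ with the traceless Hermitian matrices by
$$(x_1,x_2,x_3)\longleftrightarrow
\frac12\begin{pmatrix}x_3&x_1-ix_2\\x_1+ix_2&-x_3\end{pmatrix}.$$
Then $[a,b]=i\,a\wedge b$, and with $z=x+iy$ the $H$-system becomes
$u_{z\bar z}=[u_{\bar z},u_z]$. For each $k\neq0,1$, this is the
integrability condition of
\begin{equation}\label{lax}
\Psi_z=(k-1)\,u_z\Psi,\qquad\Psi_{\bar z}=(1-1/k)\,u_{\bar z}\Psi .
\end{equation}

Let $\Lambda$ be the Hilbert Lie group of loops
$\{|k|=1\}\to{\rm SL}(2,\C)$ of class $W^{2,2}$. Let $\Lambda^-$ be the
subgroup of loops whose Fourier series contain no positive powers of $k$.
These extend holomorphically to $1<|k|\le\infty$. Let $\Omega$ be the
subgroup of loops in ${\rm SU}(2)$ that equal $I$ at $k=1$. We use two
known facts.
\begin{enumerate}
\item Every $\Phi\in\Lambda$ has a unique factorization $\Phi=B^{-1}F$ with
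$B\in\Lambda^-$ and $F\in\Omega$, and the factors depend smoothly on $\Phi$
(\cite[Theorem 8.1.1]{PrSe}; see \cite{DPW} for Sobolev loops).
\item If $f$ is a real analytic map from an open disc into the Lie algebra
of $\Lambda^-$, then $B_{\bar z}=fB$ has a smooth solution with values in
$\Lambda^-$. This is the $\bar\partial$-problem of \cite[Section 4]{DPW}.
\end{enumerate}
Define a smooth map $\cS:\Lambda\to\R^3$ by
$\cS(\Phi)=\partial_kF|_{k=1}$. It is invariant under left multiplication
by $\Lambda^-$.

Let $\cP$ be the Hilbert space of traceless loops
$\xi=\sum_{j\le1}\xi_jk^j$ of class $W^{2,2}$. A \emph{potential} is a
holomorphic or meromorphic map into $\cP$. Suppose that $\Phi$ is a
holomorphic map into $\Lambda$ with $\Phi_z=\xi\Phi$ for a potential
$\xi$, and let $u=\cS(\Phi)$. Then
$$F_zF^{-1}=B_zB^{-1}+B\xi B^{-1},\qquad
-(F_zF^{-1})^*=F_{\bar z}F^{-1}=B_{\bar z}B^{-1}.$$
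So $F_zF^{-1}$ is a polynomial in $k$ of degree at most one, and it
vanishes at $k=1$. Differentiating at $k=1$, we see that it is $(k-1)u_z$.
Thus $F$ solves \eqref{lax}, and $u$ solves the $H$-system. Writing
$b=B|_{k=\infty}$, we also obtain
\begin{equation}\label{be}
u_z=b\,\xi_1b^{-1},\qquad B_z=(k-1)u_zB-B\xi,\qquad
B_{\bar z}=(1-1/k)u_{\bar z}B .
\end{equation}
By analytic continuation these identities hold for $1\le|k|<\infty$.

Conversely, let $u$ be a solution on an open disc. It is real analytic.
Integrate \eqref{lax} to a map $F$ into $\Omega$, and solve the last
equation of \eqref{be} in $\Lambda^-$. Then $\Phi=B^{-1}F$ is holomorphic,
$\Phi_z\Phi^{-1}$ is a potential, and $\cS(\Phi)=u$ up to a translation.

\begin{defi}
A potential $\xi$ on a disc, with finitely many poles, is \emph{regular}
if each $\Lambda$-valued solution of $\Phi_z=\xi\Phi$ is single valued,
and extends holomorphically across each pole after left multiplication by
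a $\Lambda^-$-valued map defined on a punctured neighbourhood.
\end{defi}

For a regular potential, $\cS(\Phi)$ extends smoothly across the poles, so
it solves the $H$-system on the whole disc. Let $U=\{|w|<2\}$. Bounded
holomorphic potentials on $U$ are given the supremum norm.

\begin{teo}\label{insert}
There are $\delta,C>0$ and $\ep_0\in(0,1)$ with the following property.
Let $0<\ep<\ep_0$ and $n\ge n_0$. To each holomorphic potential
$\widehat\xi$ on $U$ with $\|\widehat\xi-\ep km^0\|<\delta\ep$ we can
assign a rational potential $\Gamma_n(\widehat\xi)$, with poles in
$|w|<1/5$, such that:
\begin{enumerate}
\item $\widehat\xi+\Gamma_n$ is regular.
\item On $|w|\ge1/2$ we have $\|\Gamma_n(w)\|\le C\ep/|w|$, and $\Gamma_n$
depends holomorphically on $\widehat\xi$.
\item For some value $k=k_n$ with $|k_n|>1$, the system
$Y'=(\widehat\xi+\Gamma_n)Y$ has a solution $V/\psi$ in the interior of
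$K$. Here $V,\psi$ are holomorphic, $\psi$ has exactly $n$ zeros, all in
$|w|<1/5$, and $|V|,\,1/|V|,\,|V'|\le C$.
\end{enumerate}
\end{teo}

\begin{proof}
Let $\xi$ be holomorphic on $U$ with $\|\xi-\ep km^0\|<2\delta_1\ep$, and
solve $\Theta'=\xi\Theta$, $\Theta(0)=I$. Then $\Theta=I+O(\ep)$. By the
inverse function theorem we can write $\Theta=TQ$, where $T\in\Lambda^-$
and $Q-I$ contains only positive powers of $k$. Both factors are
$I+O(\ep)$, and are holomorphic in $w$ and $\xi$. In the identity
$$Q'Q^{-1}=T^{-1}\xi T-T^{-1}T',$$
the left side has only powers $k^j$ with $j\ge1$, and the right side only
powers with $j\le1$. So both equal $\ep km$, where
$\ep m=T_\infty^{-1}\xi_1T_\infty$ and $T_\infty=T|_{k=\infty}$. Hence
$m=m^0+O(\delta_1+\ep)$ on $U$, and therefore also in $\cA$.

For small $\delta_1$ and $\ep_0$, Theorem \ref{poles} applies to $m$. It
gives $M=m+M_-$, which is meromorphic on $U$. The potential $\ep kM$ is
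regular, by Lemma \ref{darboux} with $\mu=\ep k$. In fact, \eqref{pq} is
then a holomorphic system over the Banach algebra of scalar loops, the
element $1/\mu-1/\kappa$ is invertible in that algebra, and $C_{\ep k}$
takes values in $\Lambda^-$. If $Y'=\ep kMY$, then $TY$ has potential
$$\xi+E(\xi),\qquad E(\xi)=\ep k\,TM_-T^{-1}.$$
This potential is therefore regular. By part b) of Lemma \ref{darboux}, it
has the third property, with $k_n=\kappa/\ep$ and
$V=T|_{k=k_n}(-A,1)^T$.

It remains to adjust the holomorphic part. We have
$E=\ep kM_-+O(\ep^2)$ on $1/4\le|w|<2$, uniformly in $n$. So
$E_+=O(\ep^2)$ on $U$, and $\|E_-(w)\|\le C\ep/|w|$ for $|w|\ge1/2$. By
Cauchy's estimates, $E_+$ is Lipschitz with constant $O(\ep)$ on the ball
$\|\xi-\ep km^0\|\le\delta_1\ep$. Put $\delta=\delta_1/4$ and decrease
$\ep_0$. Lemma \ref{graves}, with $L$ the identity, solves
$\xi+E_+(\xi)=\widehat\xi$ holomorphically in $\widehat\xi$. We take
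$\Gamma_n(\widehat\xi)=E_-(\xi)$.
\end{proof}

Next we study boundary values. Let $u^0$ be a solution on a disc of radius
greater than one. A \emph{Jacobi field} is a solution $v$ of
$$\Delta v=2(u^0_x\wedge v_y+v_x\wedge u^0_y).$$
We call $u^0$ \emph{non-degenerate} if no non-zero Jacobi field on
$\overline\D$ vanishes on $\S^1$. Represent $u^0$ by a holomorphic map
$\Phi^0$ with potential $\xi^0$.

For $\eta\in L^2(\S^1,\cP)$, let $\Phi_\eta(\theta)$, $0\le\theta\le2\pi$,
be the solution of
$$\frac{d\Phi}{d\theta}=ie^{i\theta}(\xi^0+\eta)\Phi$$
whose initial value is $\Phi^0|_{z=1}$. Let $\cF(\eta)$ be the function
$\frac d{d\theta}\cS(\Phi_\eta)$ minus its mean. The path $\Phi_\eta$
depends smoothly on $\eta$ in the $W^{1,2}$ norm. So $\cF$ is a smooth map
into the space $L^2_0$ of functions in $L^2(\S^1,\R^3)$ with zero mean.

Let $\cH\subset L^2(\S^1,\cP)$ be the Hardy space of $\D$. Its elements
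satisfy
\begin{equation}\label{hardy}
\|\eta(z)\|\le C\|\eta\|_{L^2}(1-|z|)^{-1/2}.
\end{equation}
Suppose that $\eta$ is the sum of an element of $\cH$ and a rational
potential with poles in $\D$, and that $\xi^0+\eta$ is regular. By
\eqref{hardy}, this potential is integrable along the radius ending at
$z=1$, near that point. So it has a solution $\Phi$ whose radial limit
there is $\Phi^0|_{z=1}$. Since $\eta(re^{i\theta})\to\eta(e^{i\theta})$
in $L^2$ as $r\to1$, we get $\Phi(re^{i\theta})\to\Phi_\eta(\theta)$ in
$W^{1,2}$. Hence $u=\cS(\Phi)$ is continuous in $\overline\D$, and it has
finite energy by \eqref{be}. In this situation,
\begin{equation}\label{bridge}
\text{if $\cF(\eta)=dg/d\theta$, then a translate of $u$ solves
\eqref{dir}.}
\end{equation}

\begin{teo}\label{onto}
If $u^0$ is non-degenerate, then $d\cF_0:\cH\to L^2_0$ is onto.
\end{teo}

\begin{proof}
We write $\Phi^0=B^{-1}F$. First we show that the range is closed. For
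$\eta\in\cH$, the first identity of \eqref{be} expresses
$\cF(\eta)=izu_z+(izu_z)^*$ in terms of the potential. Differentiating it,
$$d\cF_0(\eta)=J\eta_1+(J\eta_1)^*+\mathcal K\eta,\qquad
JX=iz\,bXb^{-1}.$$
The operator $\mathcal K$ comes from the variation of $b$. That variation
is bounded in $W^{1,2}$, so $\mathcal K$ is compact. Let $P$ be the
projection onto non-negative Fourier modes in $\theta$. Its commutator with
the smooth invertible multiplier $J$ is compact, and $Pf+(Pf)^*=f$ for
$f\in L^2_0$. Thus $f\mapsto d\cF_0(kPJ^{-1}f)$ is a compact perturbation
of the identity of $L^2_0$. The range of $d\cF_0|_\cH$ then contains a
closed subspace of finite codimension, and is closed.

Now we show that it is dense. Let $v$ be a Jacobi field on a disc of radius
$r>1$. The form
$$F^{-1}\big((k-1)v_z\,dz+(1-1/k)v_{\bar z}\,d\bar z\big)F$$
is closed, because this is the linearized integrability condition of
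\eqref{lax}. Let $\gamma$ be its primitive that vanishes at $z=1$. It takes
values in the Lie algebra of $\Omega$, and
$\partial_k\gamma|_{k=1}=v-v(1)$. The function
$$\big(\Phi^0\gamma(\Phi^0)^{-1}\big)_{\bar z}
=(1-1/k)B^{-1}v_{\bar z}B$$
takes values in the Lie algebra of $\Lambda^-$. By the Cauchy transform,
there is a smooth map $\beta$ into this Lie algebra, vanishing at $z=1$,
such that $\chi=\Phi^0\gamma(\Phi^0)^{-1}+\beta$ is holomorphic near
$\overline\D$. Then
$$\eta=\chi_z+[\chi,\xi^0]=(k-1)B^{-1}v_zB+\beta_z+[\beta,\xi^0]$$
belongs to $\cH$. The variation of $\Phi^0$ that it induces is
$\chi\Phi^0=\Phi^0\gamma+\beta\Phi^0$. Since $\cS$ is invariant under
$\Lambda^-$, the variation of $\cS(\Phi^0)$ is $v-v(1)$. So
$d\cF_0(\eta)=v_\theta$.

Finally, let $f:\S^1\to\R^3$ be smooth. By non-degeneracy and Schauder
theory, for each $r>1$ close to one there is a Jacobi field $v_r$ on
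$|z|\le r$ with $v_r(re^{i\theta})=f(e^{i\theta})$, and $v_r|_{\S^1}\to f$
in $C^1$ as $r\to1$. Hence the range is dense.
\end{proof}

\section{The Dirichlet problem}

We can now prove the main result.

\begin{teo}\label{main}
Suppose that \eqref{dir} has a solution in $C^1(\overline\D)$ for the
datum $g_0$. Then every neighbourhood of $g_0$ in $\cB$ contains a
non-empty open set $\mathcal O$ with the following property. There are
$c_1,c_2>0$ such that, for every $g\in\mathcal O$ and every $n\ge n_0$,
problem \eqref{dir} has a solution $u_n$ with
$$\int_\D|\nabla u_n|^2\ge c_1n-c_2 .$$
\end{teo}

\begin{proof}
We first reduce to the non-degenerate case. Let $u$ be the given solution.
The Jacobi operators of the solutions $u(rz)$, with zero boundary values in
$C^{2,\alpha}(\overline\D)$, are Fredholm of index zero and depend
analytically on $r\in(-1,1)$. For $r=0$ we get the Laplacian. So they are
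invertible except for a discrete set of values of $r$. Moreover,
$u(re^{i\theta})\to g_0$ in $\cB$ as $r\to1$. We may therefore assume that
$g_0$ is the boundary value of a non-degenerate solution $u^0$, defined on
a larger disc. By Theorem \ref{onto}, the operator $L=d\cF_0|_\cH$ between
real Hilbert spaces has a bounded right inverse, of norm $N$ say.

Next we choose where to insert the poles. We use three parameters, to be
fixed in this order: $\rho\ge4$ large, $s>0$ small, and $d>0$ small. Put
$$a=1-d,\qquad\sigma=\frac d\rho,\qquad w=\frac{z-a}\sigma,\qquad
\ep=\frac{s\sqrt d}\rho .$$
Until these parameters are fixed, $C$ denotes constants independent of them
and of $n$. On $\S^1$ we have $\Re w\le\rho\le|w|$, and so
$|2\rho-w|\ge|w|$. Also,
\begin{equation}\label{poisson}
\int_0^{2\pi}\frac{d\theta}{|\sigma w|^2}=\frac{2\pi}{1-a^2}
\le\frac{2\pi}d .
\end{equation}
Consequently, the potential
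$$\nu(z)=\frac\ep\sigma\,k\,m^0(w)\Big(1-\frac w{2\rho}\Big)^{-3}$$
belongs to $\cH$ and satisfies $\|\nu\|_{L^2}\le C\rho^2s$.

Given $\eta\in\cH$, the potential $\xi^0+\nu+\eta$ is written in the
coordinate $w\in U$ as
$\widehat\xi(w)=\sigma(\xi^0+\nu+\eta)(a+\sigma w)$. On $U$ we have
$1-|z|\ge d/2$, so \eqref{hardy} gives
$$\frac1\ep\,\|\widehat\xi-\ep km^0\|
\le C\Big(\frac{\sqrt d}s+\frac1\rho+\frac{\|\eta\|_{L^2}}s\Big).$$
Thus there is $c>0$, independent of the parameters, such that Theorem
\ref{insert} applies whenever $\|\eta\|_{L^2}<2cs$, provided $\rho$ is
large and $d$ is small in terms of $s$. Define
$$\gamma_n(\eta)(z)=\sigma^{-1}\,\Gamma_n(\widehat\xi)(w).$$
Then $\xi^0+\nu+\eta+\gamma_n(\eta)$ is a regular potential on $\D$. By
\eqref{poisson},
\begin{equation}\label{small}
\|\gamma_n(\eta)\|_{L^2(\S^1)}\le C\ep/\sqrt d=Cs/\rho .
\end{equation}
Since $\gamma_n$ is holomorphic in $\eta$, it is Lipschitz with constant
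$C/\rho$ on the ball $\|\eta\|_{L^2}\le cs$.

Now we solve the boundary condition. On that ball, consider
$$\cE_n(\eta)=\cF\big(\nu+\eta+\gamma_n(\eta)\big).$$
The argument of $\cF$ has norm at most $C\rho^2s$, and $d\cF$ is
continuous. So the Lipschitz constant of $\cE_n-L$ is at most
$C/\rho+o(1)$, where $o(1)\to0$ as $\rho^2s\to0$, uniformly in $n$ and
$d$. Taking $\rho$ large and then $s$ small, we make it at most $1/(2N)$.
By \eqref{small}, we can also arrange that
$\|\cE_n(0)-\cF(\nu)\|\le cs/(4N)$. Lemma \ref{graves} and \eqref{bridge}
then give a solution $u_n$ of \eqref{dir} for every $n\ge n_0$ and every
$g\in\cB$ such that
\begin{equation}\label{open}
\Big\|\frac{dg}{d\theta}-\cF(\nu)\Big\|_{L^2}<\frac{cs}{4N}.
\end{equation}
This condition is open and does not depend on $n$. Moreover,
$\cF(\nu)\to\cF(0)=dg_0/d\theta$ as $s\to0$, uniformly in $d$. For small
$s$, the set \eqref{open} therefore meets the given neighbourhood of $g_0$
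in a non-empty open set $\mathcal O$. We now fix $\rho,s,d$.

It remains to estimate the energy. From here on, bounds are uniform in $n$
and $g\in\mathcal O$. Let $\xi$ be the potential of $u_n$, let
$\Phi=B^{-1}F$ be the corresponding holomorphic map, and let $\D'$ be the
disc $|w|<1/2$. The integral of $\|\xi\|$ along the real segment from
$z=1$ to $\partial\D'$ is bounded, and $\xi$ is bounded on $\partial\D'$.
So $\Phi$ is bounded on $\partial\D'$. As $F$ is unitary, $B=F\Phi^{-1}$
is bounded there for $|k|=1$, and hence for $1\le|k|\le\infty$ by the
maximum principle. Since $\det B=1$, so is $B^{-1}$. By \eqref{be},
$\nabla u_n$ is bounded on $\partial\D'$, and so are $B_z,B_{\bar z}$ for
$|k|=1$. The maximum principle again extends the last two bounds to
$|k|\ge1$.

Take $k_n,V,\psi$ from Theorem \ref{insert}, and put
$$\Psi_0=B|_{k=k_n}V,\qquad\Psi=\Psi_0/\psi .$$
On $\partial\D'$, the quantities $|\Psi_0|$, $1/|\Psi_0|$ and
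$|\nabla\Psi_0|$ are bounded. By \eqref{be}, $\Psi$ solves \eqref{lax} for
$u_n$ and $k=k_n$ away from the zeros of $\psi$. That system is smooth and
integrable on all of $\D$. Hence $\Psi$ extends smoothly to
$\overline{\D'}$, and it has no zeros.

Consider the form $\vartheta=\Im(\Psi^*d\Psi)/|\Psi|^2$. If $\perp$
denotes the component orthogonal to $\Psi$, then
$$d\vartheta=2\,\frac{|\Psi_z^\perp|^2-|\Psi_{\bar z}^\perp|^2}{|\Psi|^2}
\,dx\wedge dy .$$
Since $|1-1/k_n|\le2$, the second equation of \eqref{lax} gives
$|\Psi_{\bar z}|\le C|\nabla u_n||\Psi|$. By Stokes' theorem and the
argument principle,
$$-C\int_{\D'}|\nabla u_n|^2\le\int_{\partial\D'}\vartheta
=\int_{\partial\D'}\frac{\Im(\Psi_0^*d\Psi_0)}{|\Psi_0|^2}
-\int_{\partial\D'}d\arg\psi\le C-2\pi n .$$
This is the required estimate.
\end{proof}

\section{Applications}

Let $\cG$ be the interior in $\cB$ of the set of data for which
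\eqref{dir} has solutions of arbitrarily large energy. Our first
consequence answers the multiplicity problem in the range of the
Brezis--Coron theorem.

\begin{cor}\label{dense}
The open set $\cG$ is dense in $\{g\in\cB:\max|g|<1\}$.
\end{cor}

\begin{proof}
Smooth data are dense in this set. For a smooth $g$ with $\max|g|<1$,
problem \eqref{dir} has a solution that is smooth in $\overline\D$
(\cite{Hil}; see also \cite[Chapter III]{Str2}). Now apply Theorem
\ref{main}.
\end{proof}

Some data must be excluded, since constant ones have a unique solution
\cite{Wen}. On the other hand, because $\cG$ is open, the phenomenon is not
caused by a lack of regularity of $g$.

\begin{cor}
There is a non-empty open subset of $C^\infty(\S^1,\R^3)$ on which
\eqref{dir} has infinitely many solutions. There are trigonometric
polynomials $g$, arbitrarily small in $\cB$, for which the energy of the
solutions of \eqref{dir} is unbounded.
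\end{cor}

\begin{proof}
The inclusion of $C^\infty(\S^1,\R^3)$ in $\cB$ is continuous,
trigonometric polynomials are dense in $\cB$, and $0$ lies in the closure
of $\cG$.
\end{proof}

We may also keep the datum fixed and let the mean curvature vary.

\begin{cor}
For every $g$ in a residual subset of $\cB$, the problem
$\Delta u=2H\,u_x\wedge u_y$, $u|_{\S^1}=g$, has solutions of arbitrarily
large energy for an open and dense set of values of $H$ in the interval
$|H|\max|g|<1$.
\end{cor}

\begin{proof}
For $H\neq0$, the map $u$ solves this problem if and only if $Hu$ solves
\eqref{dir} with datum $Hg$. By Corollary \ref{dense}, for each rational
$H\neq0$ the set of $g$ such that $Hg\in\cG$ or $|H|\max|g|>1$ is open and
dense. Let $g$ lie in all these sets. Then $\{H:Hg\in\cG\}$ is open, and
contains every non-zero rational number of the interval.
\end{proof}

We close with two comments on the scope of these results. The solutions
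$u_n$ are not required to be conformal, so our statements concern the
Dirichlet problem and not Plateau's problem. Also, the perturbation $\nu$
concentrates at a boundary point and is small only in an integral norm.
We do not know whether Corollary \ref{dense} remains true with density in
the $C^\infty$ topology.

\end{document}
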